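\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\local}{$\mathsf{LOCAL}$\xspace}
\newcommand{\lca}{$\mathsf{LCA}$\xspace}
\newcommand{\volume}{$\mathsf{VOLUME}$\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\fA}{\mathcal{A}}
\newcommand{\fB}{\mathcal{B}}
\newcommand{\fE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\fM}{\mathcal{M}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vbl}{vbl}
\DeclareMathOperator{\dom}{dom}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{The Local Computation Complexity of the Lov\'asz Local Lemma\\ up to Shearer's Threshold}
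\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lov\'asz Local Lemma (LLL) guarantees a solution whenever all bad events have probability $p<(d-1)^{d-1}/d^d\approx 1/(ed)$, where $d$ is the dependency degree, and this threshold is sharp. Local computation algorithms (\lca{}s) with polylogarithmically many probes were known only under much stronger conditions of the form $p\le d^{-c}$.

We show that on constant degree graphs $O(\log n)$ probes suffice for every $p$ below the threshold, and more generally under Shearer's criterion with any constant slack. This matches the lower bound of [Brandt, Grunau, Rozho\v{n} PODC 2021]. The proof is a local reduction from Shearer's criterion to any polynomial criterion. It also lowers the randomized \local complexity in this range from $O(\log n)$ to $\poly(\log\log n)$.

In addition, we prove that a locally checkable problem with randomized \lca complexity $o(\log n/\log\log n)$ has deterministic complexity $O(\log^* n)$. This was known for $o(\sqrt{\log n})$ and is conjectured for $o(\log n)$.
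\end{abstract}

\section{Introduction}

A solution to a constraint problem on a huge graph may be too large to compute or store, even though each user needs only a few of its values. A local computation algorithm (\lca) \cite{RTVX11,ARVX12} serves such users one at a time. Asked about a node, it probes a small part of the input and returns the value of that node. The queries share a random string and nothing else, yet their answers must fit together into one valid solution. The cost of the algorithm is the largest number of probes spent on a query. Throughout the paper, graphs have $n$ nodes and constant maximum degree.

\paragraph{Lov\'asz Local Lemma}
An instance of the LLL \cite{EL75} consists of bad events defined on independent variables. Each event has probability at most $p$ and shares variables with at most $d$ others, and the goal is an assignment under which no event holds. Shearer \cite{She85} showed that one exists if
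\[
 p<p^*(d):=\frac{(d-1)^{d-1}}{d^d}.
\]
Since $p^*(d)>1/(ed)$, this covers the familiar criteria $epd\le 1$ and $4pd\le 1$. For $p>p^*(d)$ there are instances without a solution.\footnote{Let $a_0=p$ and $a_{h+1}=p/(1-a_h)^{d-1}$. As $a_{h+1}/a_h\ge p/p^*(d)$, there is a first $H$ with $a_H\ge1$. In the complete $(d-1)$-ary tree of height $H$, put on the parent edge of each node of height $h<H$ a bit that is $0$ with probability $a_h$. The event of a node is that all its child edges carry $1$ and its parent edge, if any, carries $0$. All events have probability at most $p$, and one of them always holds.} Shearer also gave an exact criterion for events of unequal probabilities (Definition~\ref{def:shearer}).

\paragraph{Local Algorithms for the LLL}
Brandt, Grunau and Rozho\v{n} \cite{BGR21} proved that $\Omega(\log n)$ probes are needed already for $p=2^{-d}$. They also proved that $O(\log n)$ probes suffice under the polynomial criterion $p\le(ed)^{-c}$, for a large constant $c$. Later algorithms keep a polynomial loss. Davies-Peck \cite{Dav25} handles growing degrees with $p\le d^{-10-\Omega(1)}$. Dorobisz and Kozik \cite{DK23} reach roughly $p\le d^{-3}$ for hypergraph coloring, with polylogarithmic time per query. Near the threshold, the best known \lca, due to Achlioptas, Gouleakis and Iliopoulos \cite{AGI20}, makes $n^{\Omega(1)}$ probes.

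The \local model has the same divide. Under a polynomial criterion, $\poly(\log\log n)$ rounds suffice for constant degree \cite{FG17,RG20,GHMN26}, and by a recent result for all degrees when $pd^{1000}<1$ \cite{FGHMN26}. For $ep(d+1)<1$, the best bound we know of is $O(\log n)$ rounds, even for constant degree \cite{CPS17}.

\paragraph{Our Work on the LLL}
Our main result removes the polynomial loss.

\begin{theorem}\label{thm:lll}
Fix $d\ge2$ and $\eps>0$. On graphs of maximum degree $d$, the LLL under Shearer's criterion with slack $\eps$ can be solved with $O(\log n)$ probes in the randomized \lca and \volume models. In particular, this holds for every fixed $p<p^*(d)$.
\end{theorem}

For every constant $d$ large enough for the lower bound of \cite{BGR21} to apply, the randomized \lca complexity is therefore as follows.
\begin{center}
\begin{tabular}{lll}
$p<2^{-d}$ & $O(\log^* n)$ & \cite{BMU19,BGR20,EMR14}\\
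$2^{-d}\le p<p^*(d)$ & $\Theta(\log n)$ & \cite{BGR21} and Theorem~\ref{thm:lll}\\
$p>p^*(d)$ & a solution need not exist & \cite{She85}
\end{tabular}
\end{center}
We do not treat the single value $p=p^*(d)$. Some slack is necessary in general: for $d=2$ and $p=p^*(2)=1/4$, the LLL includes the global problem of orienting a cycle consistently.

Theorem~\ref{thm:lll} follows from a reduction that is not tied to one model.

\begin{theorem}\label{thm:reduction}
For all $d\ge2$, $c\ge1$ and $\eps>0$ there is a constant $\rho$ such that the following holds. An LLL instance with slack $\eps$ on a graph $G$ of maximum degree $d$ can be turned, in $O(1)$ rounds, into an LLL instance with dependency graph $G^\rho$ whose events have probability at most $(ed')^{-c}$, where $d'=(d+1)^\rho$ bounds the degree of $G^\rho$. From any solution of the new instance and any proper $O(1)$-coloring of $G^\rho$, a solution of the original instance can be computed deterministically in $O(1)$ rounds.
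\end{theorem}

\begin{corollary}\label{cor:local}
On constant degree graphs, the LLL under Shearer's criterion with constant slack can be solved in $\poly(\log\log n)$ rounds of the randomized \local model.
\end{corollary}

The hidden constants grow very quickly with $d$ and $1/\eps$, and we make no claim for unbounded degrees.

\paragraph{Our Work on Locally Checkable Labelings}
Every locally checkable labeling problem (LCL) with sublogarithmic randomized \local complexity reduces to the LLL \cite{CP19}, and hence has \lca complexity $O(\log n)$. Which complexities can occur below $\log n$? It is shown in \cite{BGR21} that $o(\sqrt{\log n})$ probes can be sped up to $O(\log^* n)$, and conjectured there that the same is true of $o(\log n)$ probes. Peng's recent account of the landscape \cite{Pen26} lists the whole interval between $\sqrt{\log n}$ and $\log n$ as open. We close most of it.

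\begin{theorem}\label{thm:speedup}
Every LCL with a randomized \lca of probe complexity $o(\log n/\log\log n)$ has a deterministic \volume algorithm, and hence a deterministic \lca, of probe complexity $O(\log^* n)$.
\end{theorem}

This falls short of the conjecture by a factor of $\log\log n$, which we were not able to remove.

\paragraph{Further Related Work: Origins of the Techniques}
We use the resampling table of Moser and Tardos \cite{MT10}, whose analysis was extended to Shearer's criterion by Kolipaka and Szegedy \cite{KS11} and phrased through witness DAGs by Haeupler and Harris \cite{HH17}. Choosing the table so that no large witness is consistent with it goes back to Chandrasekaran, Goyal and Haeupler \cite{CGH13}. Cutting a witness where its boundary is small is an idea of Cs\'oka et al.\ \cite{CGMPT22}, used also by Davies-Peck \cite{Dav25}. Amplifying the exponent of a criterion through an auxiliary LLL instance appears in \cite{CP19,FG17,FGHMN26}, where the starting exponent must already be large. The proof of Theorem~\ref{thm:speedup} builds on the method of conditional expectations \cite{ES73} and on its local form due to Bernshteyn \cite{Ber23}.

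\section{The Proofs in a Nutshell}

\paragraph{The Gap Result of Theorem~\ref{thm:speedup}}
Run a $t$-probe algorithm with random identifiers from a fixed range $[N]$. Every way of failing is an event of probability about $1/N$ that lives on a connected set of $O(t)$ nodes. We want to fix the identifiers greedily so that none of these events occurs. A node lies in $2^{O(t)}$ such sets, so it can keep each conditional probability from growing by more than a factor $2^{O(t)}$. Over $O(t)$ nodes this loses $2^{O(t^2)}$, which gives the threshold $\sqrt{\log n}$ again.

Instead, we split every set into two connected halves, and make each half responsible for the growth caused by its own nodes. A half takes care of all the sets it belongs to by controlling a single weighted sum, and passes this task on to its own halves. Each of the $O(\log t)$ levels loses $2^{O(t)}$, for a total of $2^{O(t\log t)}$.

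\paragraph{The Reduction of Theorem~\ref{thm:reduction}}
Near the threshold, the Moser--Tardos algorithm is still active after $R$ rounds with probability about $e^{-\eps R}$, while a ball of radius $R$ has about $d^R$ nodes. To reach a polynomial criterion we need failure probability $e^{-\Lambda R}$ for an arbitrarily large $\Lambda$. A witness with $\Lambda R$ resamplings inside the ball is already this rare, up to a constant factor in the exponent. The obstacle is a long, thin chain of resamplings.

We break such chains before running the algorithm. A short segment of a potential chain, called a \emph{piece}, is an unlikely event about the resampling table. We treat pieces as bad events and resample the \emph{table itself} for $k$ rounds. Some pieces survive this. But for a piece to be present at the end, some piece within $j$ piece-lengths of it must have been resampled $j$ rounds earlier, for every $j\le k$. A surviving chain of $k$ pieces thus certifies about
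\[
 k+\frac k2+\frac k3+\dots+\frac kk\approx k\ln k
\]
independent pieces, all within $O(k)$ piece-lengths of its start. The factor $\ln k$ is the gain we need.

\subsection{Definitions}

\paragraph{Notation}
We write $N[v]$ for the closed neighborhood of $v$ and $B(v,r)$ for the ball of radius $r$. The graph $G^r$ joins distinct nodes at distance at most $r$. In a graph of maximum degree $\Delta$ we have $|B(v,r)|\le(\Delta+1)^r$, and a node lies in at most $(e\Delta)^s$ connected sets of size $s$ \cite{BCKL13}.

\begin{definition}[Models]
In the \lca model, nodes have distinct identifiers from $[n]$ and numbered ports. A probe names a node and a port, and reveals the neighbor behind that port together with its degree and input. A probe is \emph{far} if it names a node that the current query has not seen. The \volume model \cite{RS20} forbids far probes, takes identifiers from a polynomial range, and replaces the shared random string by private ones at the nodes. In the \local model \cite{Lin92}, nodes exchange unbounded messages with their neighbors in synchronous rounds. Randomized algorithms must be correct everywhere with probability $1-1/\poly(n)$.
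\end{definition}

\begin{definition}[LCL]
An LCL on graphs of maximum degree $\Delta$ is given by finite input and output alphabets, a radius $r$, and a list of allowed labeled balls of radius $r$. A labeling is correct if the ball around every node is allowed.
\end{definition}

\begin{definition}[LLL]
An instance consists of independent variables with finite ranges and of events $\fE_v$, $v\in V$, where $\fE_v$ is determined by a nonempty set $\vbl(v)$ of variables. The input graph $G$ joins $u\neq v$ if $\vbl(u)\cap\vbl(v)\neq\emptyset$. Node $v$ knows its event and the distributions of its variables, and outputs values for $\vbl(v)$. The outputs must agree with each other and avoid all events. We write $p_v=\Pr[\fE_v]$. A variable is \emph{owned} by the node of smallest identifier among those that depend on it.
\end{definition}

\begin{definition}[Shearer's criterion]\label{def:shearer}
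For $U\subseteq V$ let $Z_U(x)=\sum_I\prod_{v\in I}(-x_v)$, summed over the independent sets $I\subseteq U$. A vector $x\ge0$ satisfies \emph{Shearer's criterion} if $Z_U(x)>0$ for all $U\subseteq V$. An instance has \emph{slack $\eps$} if $((1+\eps)p_v)_{v\in V}$ satisfies the criterion.
\end{definition}

\begin{definition}[Pyramids]
Two words over $V$ are equivalent if they differ by swaps of consecutive letters that are distinct and non-adjacent in $G$. An equivalence class is a \emph{heap}, and its \emph{elements} are the occurrences of letters. Two elements at equal or adjacent nodes appear in the same order in all words of the class, and these relations generate a partial order. A \emph{pyramid} is a heap with exactly one maximal (that is, last) element. The node of this element is its \emph{top}. We write $|\tau|$ for the number of elements of $\tau$, and $x^\tau$ for the product of $x_u$ over the nodes $u$ of its elements, with multiplicity.
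\end{definition}

\section{Preliminaries}\label{sec:prelim}

\begin{lemma}[\cite{Lin92,EMR14}]\label{lem:coloring}
For constant $r$, a proper $O(1)$-coloring of $G^r$ can be computed deterministically in $O(\log^*n)$ \local rounds, and with $O(\log^*n)$ probes in the \volume model.
\end{lemma}

An $O(1)$-round \local algorithm that takes some labeling as input can be simulated with $O(1)$ queries to that labeling, by exploring a ball of constant radius \cite{PR07}. We use this without further comment.

\begin{lemma}[{\cite[Theorem 3]{GHLMS16}, as stated in \cite[Lemma 3.2]{BGR21}}]\label{lem:far}
If an LCL has a randomized \lca with $t(n)$ probes, then it has one with $t(\poly(n))$ probes that makes no far probes and accepts identifiers from a polynomial range.
\end{lemma}

\begin{theorem}[{\cite[Theorem 6.1]{BGR21}}]\label{thm:poly}
There is an absolute constant $c$ such that, for every fixed $d\ge2$, the LLL with $p\le(ed)^{-c}$ has a randomized \volume algorithm with $O(\log n)$ probes.
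\end{theorem}

The original proof uses the shattering analysis of \cite{FG17}, which was later corrected in \cite{GHMN26}. We therefore give a short complete proof in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:shearer}
Let $G$ be a finite graph.
\begin{enumerate}
\item[(i)] \cite{She85,SS05} If $x$ satisfies Shearer's criterion, so does every $y$ with $0\le y\le x$. If $G$ has maximum degree at most $d\ge2$, every constant vector with value in $[0,p^*(d))$ satisfies the criterion.
\item[(ii)] \cite{CF69,Vie86,KS11} As formal power series,
\[
 \sum_{\text{pyramids }\tau\text{ with top }v}x^\tau=\frac{x_v\,Z_{V\setminus N[v]}(x)}{Z_V(x)}.
\]
If $x$ satisfies Shearer's criterion, the series converges and the identity holds numerically.
\end{enumerate}
\end{lemma}

\section{Warm-up: Speedup below $\log n/\log\log n$}\label{sec:speedup}

This section proves Theorem~\ref{thm:speedup} and is independent of the later ones. Its core is a deterministic local lemma for events on connected sets.

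\begin{lemma}\label{lem:connected}
For every $\Delta\ge2$ there is a constant $C$ such that the following holds for all $s\ge2$. Let $G$ have maximum degree $\Delta$, and let its nodes carry independent variables $X_u$ with finite ranges. For every connected set $S$ of at most $s$ nodes, let $\fF_S$ be an event that is determined by $(X_u)_{u\in S}$, is known to the nodes of $S$, and has probability at most $q=2^{-Cs\log s}$. Given a proper $\chi$-coloring of $G^s$, values that avoid all events $\fF_S$ can be found deterministically in $O(s\chi)$ rounds.
\end{lemma}

\begin{proof}
All sets in this proof are connected and have at most $s$ nodes. If $|S|\ge2$, a centroid of a spanning tree of $S$ has a branch with at least $(|S|-1)/\Delta$ and at most $|S|/2$ nodes. So $S$ can be partitioned into two connected \emph{halves}, each of size at most $(1-\frac1{2\Delta})|S|$. Fix such a partition by a rule that depends only on $G[S]$ and on the colors, which are distinct on $S$. Repeated halving reaches singletons after at most $2\Delta\ln s$ levels.

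We fix the variables one at a time. For every set $S'$ and each half $S$ of $S'$ we maintain a number $b(S',S)>0$, initially $\beta^{-|S'|}$ with $\beta=2e\Delta$. Define
\[
 m_S=\frac14+\frac{\Pr[\fF_S\mid\text{values fixed so far}]}{4q}+\sum_{S':\,S\text{ is a half of }S'}b(S',S).
\]
Always $m_S\ge1/4$. Initially the last sum is at most $\sum_{j\ge2}(e\Delta)^j\beta^{-j}=1/2$, so $m_S\le1$.

When $X_u$ is fixed to a value $x$, we go through the sets $S\ni u$ in order of decreasing size. We recompute $m_S$ and, if $|S|\ge2$, multiply $b(S,S_u)$ by the ratio of the new $m_S$ to the old one, where $S_u$ is the half of $S$ containing $u$. Note that $m_S$ does not change if $u\notin S$.

Suppose $x$ is drawn from the distribution of $X_u$. Then the expectation of the new $m_S$ equals the old $m_S$ for every $S\ni u$. This follows by downward induction on $|S|$: the conditional probability keeps its expectation, and each $b(S',S)$ is multiplied by a ratio of expectation $1$. In particular some value $x$ does not increase $m_{\{u\}}$, and we choose the first such value. No other step changes $m_{\{u\}}$, so $m_{\{u\}}\le1$ at the end.

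Let $S$ have halves $S_1$ and $S_2$. The product $b(S,S_1)b(S,S_2)$ starts at $\beta^{-2|S|}$ and is multiplied by the same factors as $m_S$, which starts at a value at most $1$. Hence at the end
\[
 m_S\le\beta^{2|S|}\,b(S,S_1)\,b(S,S_2)\le\beta^{2|S|}\,m_{S_1}m_{S_2}.
\]
The sets on one level of the halving of $S$ are disjoint, so unfolding gives $m_S\le\beta^{4\Delta s\ln s}$. The final conditional probability of $\fF_S$ is $0$ or $1$, and it is at most $4qm_S$. For large $C$ this is less than $1$, so $\fF_S$ does not occur.

The step at $u$ reads and changes only numbers belonging to sets that contain $u$. No set contains two nodes of the same color, so a whole color class can be processed in $O(s)$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speedup}]
Let the LCL have radius $r$, and let $\fA$ solve it with $t(n)=o(\log n/\log\log n)$ probes. By Lemma~\ref{lem:far} we may assume that $\fA$ makes no far probes. Let $N$ be a large constant. We always tell $\fA$ that the graph has $N$ nodes. To \emph{check} a node $v$ means to explore $B(v,r+1)$, run $\fA$ on all queries in $B(v,r)$, and test the constraint at $v$. A check sees a connected set of at most $s$ nodes, where $2\le s=O(t(N)+1)$. Thus $s\log s=o(\log N)$.

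A \emph{view} is a rooted connected graph on at most $s$ nodes with ports and inputs, in which some ports may be left dangling. There are $2^{O(s\log s)}$ views up to isomorphism. Let $\xi$ be the random string of $\fA$. A labeling $x\colon V(H)\to[N]$ of a view $H$ is \emph{bad for $\xi$} if it is injective and the check of the root, with $x$ as identifiers, finds a violation without using a dangling port.

Fix $H$ and an injective $x$. Attach a leaf to each dangling port, add isolated nodes until there are $N$ nodes, and extend $x$ to distinct identifiers. On this legal input, $\fA$ fails whenever $x$ is bad for $\xi$. So this happens with probability at most $1/N$ over $\xi$. By averaging, we can fix one string $\xi$ such that
\[
 \sum_H\Pr_{x\text{ uniform}}[x\text{ is bad for }\xi]\le 2^{O(s\log s)}/N.
\]

Now let $G$ be an input graph of any size, and let each $X_u$ be uniform in $[N]$. For a connected set $S$ of at most $s$ nodes, let $\fF_S$ be the event that the labels on $S$ are not distinct, or that they are bad for $\xi$ in the view induced by $S$ with some root. Then $\Pr[\fF_S]\le 2^{O(s\log s)}/N\le2^{-Cs\log s}$ once $N$ is large enough. Lemmas~\ref{lem:coloring} and~\ref{lem:connected} give deterministic access, with $O(\log^*n)$ probes per query, to labels that avoid all $\fF_S$.

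To answer a query, run $\fA$ with the string $\xi$ and with these labels as identifiers. Labels are distinct on every connected set of at most $s$ nodes. So everything $\fA$ sees is consistent with a legal $N$-node input, and it stops after $t(N)=O(1)$ probes. If the constraint at some node were violated, the nodes seen by its check would form a set $S$ for which $\fF_S$ occurs. Hence the output is correct.
\end{proof}

\section{From Shearer's Criterion to Polynomial Criteria}\label{sec:reduction}

In this section we prove Theorem~\ref{thm:reduction}. By Lemma~\ref{lem:shearer}(i) we may assume $\eps\le1$. Set
\[
 D=d+1,\qquad \gamma=\tfrac14\ln(1+\eps/2),\qquad
 \Lambda=\lceil c(1+8\ln D)/\gamma\rceil,\qquad k=\lceil e^{14\Lambda}\rceil .
\]
For an integer $T\ge1$, set
\[
 a=4T+3,\qquad R=ka,\qquad M=\Lambda R,\qquad
 \delta=\frac{\ln(DM+1)}{T},\qquad \eta=\frac{3D}{\eps}\sum_{s\ge T}se^{-\gamma s}.
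\]
As $T\to\infty$, the number $M$ grows linearly, so $\delta=O(\log T/T)$, and $\eta\to0$. We fix $T$ large enough that
\begin{equation}\label{eq:params}
 \delta\le1,\qquad \bigl(e(M+1)^D/\delta\bigr)^{\delta}\le e^{\gamma},\qquad kD\eta\le\gamma .
\end{equation}
All these numbers depend only on $d$, $c$ and $\eps$.

\paragraph{Tables and Runs}
A \emph{table} $\omega$ holds values $\omega(X,0),\dots,\omega(X,DM)$ for each variable $X$. In a random table these are independent samples of $X$. The \emph{block} of a node consists of the entries of the variables it owns.

A \emph{stamp} at $v$ is a vector $\sigma\in\{0,\dots,M\}^{N[v]}$. For each $X\in\vbl(v)$ it \emph{selects} the entry $\omega(X,j)$ with $j=\sum_{u:X\in\vbl(u)}\sigma_u$. The selected entries lie in the blocks of $N[v]$.

Given a sequence of nodes $v_1,v_2,\dots,v_\ell$, let $\sigma^i_u$ count the indices $i'<i$ with $v_{i'}=u$, for $u\in N[v_i]$. The sequence is a \emph{run} on $\omega$ if, for every \emph{step} $i$, the vector $\sigma^i$ is a stamp and $\fE_{v_i}$ holds on the entries it selects. In other words, a run is an execution of the Moser--Tardos algorithm that takes its samples from $\omega$. Different steps select disjoint sets of entries.

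Step $i$ \emph{points to} the last earlier step at $u$, for each $u\in N[v_i]$ that has an earlier step. So it points to at most $D$ steps. A \emph{chain} is a sequence of steps, each pointing to the next. For a set $I$ of steps, $I^{(r)}$ is the set of steps reachable from $I$ by at most $r$ pointers. We call $I$ \emph{rooted} at $i\in I$ if each of its steps is reached from $i$ by a chain inside $I$.

\paragraph{Pieces}
A piece describes part of a run, with little information about what happened before.

\begin{definition}[Piece]
A \emph{piece} $\pi$ consists of a pyramid $\tau$ of size $|\pi|:=|\tau|\ge T$, a set of at most $\delta|\pi|$ \emph{open} elements, and a stamp for each open element. The other elements get their stamps in increasing order, as follows. For an element at $v$ and for $u\in N[v]$, put $\sigma_u=0$ if no element at $u$ precedes it. Otherwise put $\sigma_u=\sigma'_u+1$, where $\sigma'$ is the stamp of the last element at $u$ that precedes it. We require that all resulting vectors are stamps, and that different elements select disjoint sets of entries.

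The piece is \emph{true} in a table if the event of each element holds on the entries selected by its stamp. Its \emph{domain} $\dom(\pi)$ is the union of $N[v]$ over the nodes $v$ of $\tau$. It is \emph{short} if all nodes of $\tau$ are within distance $2T$ of the top.
\end{definition}

Whether $\pi$ is true depends only on the blocks in $\dom(\pi)$, and $|\dom(\pi)|\le D|\pi|$. In a random table, $\pi$ is true with probability $\Pr[\pi]=p^\tau$, where $p=(p_v)_{v\in V}$. If the domains of two short pieces meet, their tops are at distance at most $4T+2<a$.

The next lemma is the only place where Shearer's criterion is used.

\begin{lemma}\label{lem:weight}
For every node $u$, we have $\sum_{\pi:\,u\in\dom(\pi)}\Pr[\pi]\,e^{2\gamma|\pi|}\le\eta$.
\end{lemma}

\begin{proof}
Let $x=(1+\eps/2)p=e^{4\gamma}p$, and fix a node $v$. Multiplying the coordinate $x_v$ by $1+\eps/3$ gives a vector below $(1+\eps)p$, which satisfies Shearer's criterion. Since $Z_V=Z_{V\setminus\{v\}}-x_vZ_{V\setminus N[v]}$, this means that $Z_V(x)-\frac\eps3x_vZ_{V\setminus N[v]}(x)>0$. By Lemma~\ref{lem:shearer}(ii), the sum of $x^\tau$ over the pyramids with top $v$ is at most $3/\eps$. So for every $s$,
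\begin{equation}\label{eq:top}
 \sum_{\tau\text{ has top }v,\ |\tau|=s}p^\tau\le\frac3\eps e^{-4\gamma s}.
\end{equation}

We need a similar bound for the pyramids that merely contain $v$. The right-hand side in Lemma~\ref{lem:shearer}(ii) equals $x_v\frac{\partial}{\partial x_v}(-\log Z_V)$. Write $-\log Z_V=\sum_{\mathbf m}g_{\mathbf m}x^{\mathbf m}$. Then exactly $m_wg_{\mathbf m}$ pyramids have top $w$ and multiplicity vector $\mathbf m$. If $m_v\ge1$ and $\sum_wm_w=s$, the number $sg_{\mathbf m}$ of all pyramids with this vector is at most $s$ times the number with top $v$. Hence, by \eqref{eq:top}, the pyramids of size $s$ that contain $v$ have total weight at most $\frac{3s}{\eps}e^{-4\gamma s}$.

On a pyramid of size $s$, the number of ways to choose the open elements and their stamps is at most
\[
 \sum_{j\le\delta s}\binom sj(M+1)^{Dj}\le\bigl(e(M+1)^D/\delta\bigr)^{\delta s}\le e^{\gamma s},
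\]
by \eqref{eq:params}. Finally, $u\in\dom(\pi)$ means that $\pi$ contains one of the at most $D$ nodes of $N[u]$. So the sum in the lemma is at most $D\sum_{s\ge T}\frac{3s}\eps e^{-4\gamma s}e^{\gamma s}e^{2\gamma s}=\eta$.
\end{proof}

In a run whose pointers spread slowly, every large enough rooted set of steps extends to a piece.

\begin{lemma}\label{lem:extract}
Consider a run on $\omega$ in which $|\{i\}^{(T)}|\le DM+1$ for all steps $i$. Let $I$ be rooted at a step $i_0$, with $|I|\ge T$. Then for some $1\le r\le T$, the steps of $I^{(r)}$ are the elements of a piece that has top $v_{i_0}$ and is true in $\omega$.
\end{lemma}

\begin{proof}
We have $|I^{(T)}|\le(DM+1)|I|=e^{\delta T}|I|$, so $|I^{(r)}|\le e^\delta|I^{(r-1)}|$ for some $1\le r\le T$. The set $I^{(r)}$ is rooted at $i_0$, so the subword it forms is a pyramid with top $v_{i_0}$. Declare the steps of $I^{(r)}\setminus I^{(r-1)}$ open and give them their stamps from the run. There are at most $(1-e^{-\delta})|I^{(r)}|\le\delta|I^{(r)}|$ of them.

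All pointers of any other step stay inside $I^{(r)}$. By induction over the steps, the stamp that the definition assigns to such a step is its stamp in the run. So the elements select disjoint sets of entries, and all their events hold.
\end{proof}

\paragraph{Resampling the Table}
The new instance has one variable for each node $u$, namely a tuple $Y_u=(Y_u^0,\dots,Y_u^k)$ of independent random copies of the block of $u$. From values of these variables we build tables $\omega_0,\dots,\omega_k$.

The table $\omega_0$ uses the blocks $Y_u^0$. For $j=1,\dots,k$, choose an inclusion-maximal family $\fM_j$ of short pieces that are true in $\omega_{j-1}$ and have pairwise disjoint domains. Obtain $\omega_j$ from $\omega_{j-1}$ by replacing the block of every node in these domains with its next copy. Everything below holds for any choice of the maximal families.

For a set $S$ of pieces, let $\dom(S)$ be the union of their domains.

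\begin{definition}[Witness]
A \emph{witness} at $v$ is a sequence $W=(S_0,\dots,S_k)$ of sets of pieces with the following properties, where $U_j=\dom(S_0)\cup\dots\cup\dom(S_j)$.
\begin{enumerate}
\item $S_0$ consists of a single piece, which has top $v$ and all its nodes in $B(v,2R)$.
\item For $j\ge1$, the pieces in $S_j$ are short, and their domains are pairwise disjoint and each meet $U_{j-1}$.
\end{enumerate}
The \emph{size} of $W$ is $\sum_j\sum_{\pi\in S_j}|\pi|$. The witness \emph{occurs} if, for all $j$, every $\pi\in S_j$ is true when each node $u$ uses the copy of its block with index $|\{j'>j:u\in\dom(S_{j'})\}|$.
\end{definition}

The bad event $\fB_v$ of the new instance is that some witness at $v$ of size at least $M$ occurs. A short piece has a domain of diameter less than $a$, so $U_k\subseteq B(v,2R+1+ka)\subseteq B(v,4R)$. Thus $\fB_v$ is an event on the variables $Y_u$ with $u\in B(v,4R)$, and $v$ can learn its description in $O(1)$ rounds. The dependency graph is $G^\rho$ with $\rho=8R$.

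\begin{lemma}\label{lem:prob}
$\Pr[\fB_v]\le e^{-\gamma M}$.
\end{lemma}

\begin{proof}
Pieces in the same set $S_j$ have disjoint domains, and pieces in different sets use different copies at every common node. So a witness occurs with probability equal to the product of $\Pr[\pi]$ over its pieces. Put $w(\pi)=\Pr[\pi]e^{\gamma|\pi|}$. It suffices to show that the sum, over all witnesses at $v$, of the product of $w$ over their pieces is at most $1$.

Given $S_0,\dots,S_j$, let $F_j$ be the sum, over all choices of $S_{j+1},\dots,S_k$, of the product of $w$ over the pieces of these sets. We claim that $F_j\le e^{(k-j)\eta|U_j|}$. This is clear for $j=k$. Let $j<k$. A piece $\pi\in S_{j+1}$ adds at most $D|\pi|$ nodes to $U_j$, and $kD\eta\le\gamma$. By induction and Lemma~\ref{lem:weight},
\begin{align*}
 F_j&\le e^{(k-j-1)\eta|U_j|}\sum_{S_{j+1}}\ \prod_{\pi\in S_{j+1}}\Pr[\pi]e^{2\gamma|\pi|}\\
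 &\le e^{(k-j-1)\eta|U_j|}\prod_{\pi:\,\dom(\pi)\cap U_j\ne\emptyset}\bigl(1+\Pr[\pi]e^{2\gamma|\pi|}\bigr)\le e^{(k-j)\eta|U_j|}.
\end{align*}
Summing over the piece $\pi_0$ in $S_0$, the total is at most $\sum_{\pi_0}w(\pi_0)e^{k\eta D|\pi_0|}\le\eta\le1$, again by Lemma~\ref{lem:weight}.
\end{proof}

\begin{lemma}\label{lem:history}
Let $\pi_0$ be a piece with top $v$ and all its nodes in $B(v,2R)$, and suppose that it is true in $\omega_k$. Then there is an occurring witness with $S_0=\{\pi_0\}$ and the following property. If $\pi$ is a short piece that is true in $\omega_k$ and $\dom(\pi)\subseteq\dom(\pi_0)$, then for every $1\le j\le k$ some piece of $S_j$ has its top at distance less than $ja$ from the top of $\pi$.
\end{lemma}

\begin{proof}
For $j=1,\dots,k$, let $S_j$ consist of the pieces of $\fM_{k+1-j}$ whose domains meet $U_{j-1}$. This is a witness, and for every $j\ge0$ the pieces of $S_j$ are true in $\omega_{k-j}$. Let $u\in\dom(S_j)$. Every piece of $\fM_1,\dots,\fM_{k-j}$ whose domain contains $u$ has been put into the corresponding set $S_{j'}$ with $j'>j$. So $\omega_{k-j}$ uses at $u$ exactly the copy named in the definition, and the witness occurs.

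For the second part, we construct short pieces $\pi=\pi^0,\pi^1,\dots,\pi^k$ such that $\pi^j$ is true in $\omega_{k-j}$ and $\dom(\pi^j)\subseteq U_j$. Given $\pi^{j-1}$, suppose that no domain of a piece in $\fM_{k+1-j}$ meets $\dom(\pi^{j-1})$. Then $\pi^{j-1}$ was already true in $\omega_{k-j}$ and could be added to $\fM_{k+1-j}$, contradicting maximality. So the domain of some $\pi^j\in\fM_{k+1-j}$ meets $\dom(\pi^{j-1})$. This piece lies in $S_j$, and its top is at distance less than $a$ from the top of $\pi^{j-1}$.
\end{proof}

\paragraph{All Runs on the Final Table are Shallow}
The next lemma is deterministic. Its statement (B) is needed only for the induction, where it lets us apply Lemma~\ref{lem:extract}.

\begin{lemma}\label{lem:shallow}
Suppose that no event $\fB_v$ occurs. Then every step $i$ of every run on $\omega_k$ satisfies:
\begin{enumerate}
\item[(A)] every chain starting at $i$ has at most $M$ steps;
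\item[(B)] $|\{i\}^{(T)}|\le M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. End the run at the first step $i$ that violates (A) or (B), and let $v=v_i$. The at most $D$ steps that $i$ points to satisfy (B), so $|\{i\}^{(T)}|\le DM+1$. Hence Lemma~\ref{lem:extract} applies to this run. We show that $\fB_v$ occurs.

If (B) fails, apply Lemma~\ref{lem:extract} to $I=\{i\}^{(T)}$. This gives a true piece with top $v$, of size more than $M$, with its nodes in $B(v,2T)$. By Lemma~\ref{lem:history}, $\fB_v$ occurs.

If (A) fails, take a chain of $M+1$ steps starting at $i$. Consecutive steps of a chain are at equal or adjacent nodes. Let $P$ be the initial part of the chain up to and including its first step at distance $R$ from $v$, or the whole chain if there is no such step. In both cases $|P|\ge T$. Apply Lemma~\ref{lem:extract} to $I=P^{(2T)}$. This gives a true piece $\pi_0$ with top $v$ that contains all steps of $P^{(2T)}$ and has its nodes in $B(v,R+3T)\subseteq B(v,2R)$. Let $W=(S_0,\dots,S_k)$ be the witness that Lemma~\ref{lem:history} provides for $\pi_0$. If $P$ is the whole chain, then $|\pi_0|>M$ and we are done.

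Otherwise $P$ ends at distance $R=ka$ from $v$. For $h=0,\dots,k-1$, choose a step $i_h$ of $P$ at distance exactly $ha$ from $v$. At least $a\ge T$ steps follow it in $P$, so $|\{i_h\}^{(T)}|\ge T$. Lemma~\ref{lem:extract}, applied to $\{i_h\}^{(T)}$, gives a true piece with top $v_{i_h}$ whose steps lie in $\{i_h\}^{(2T)}\subseteq P^{(2T)}$. This piece is short, and its domain is contained in $\dom(\pi_0)$.

Fix $1\le j\le k$. By Lemma~\ref{lem:history}, for each of the $k$ values of $h$ the set $S_j$ contains a piece whose top has distance from $v$ strictly between $(h-j)a$ and $(h+j)a$. One piece can serve at most $2j$ values of $h$. Therefore $|S_j|\ge k/(2j)$. Every piece has size at least $T$, so the size of $W$ is at least
\[
 T\sum_{j=1}^k\frac{k}{2j}\ \ge\ \frac{Tk\ln k}{2}\ \ge\ 7\Lambda Tk\ \ge\ \Lambda ka=M .
\]
Again $\fB_v$ occurs, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
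The new instance consists of the events $\fB_v$. With $d'=D^{8R}$, Lemma~\ref{lem:prob} and the choice of $\Lambda$ give
\[
 \Pr[\fB_v]\le e^{-\gamma\Lambda R}\le e^{-c(1+8\ln D)R}\le(ed')^{-c}.
\]

Suppose we are given values $Y_u$ that avoid all $\fB_v$, and a proper $O(1)$-coloring of $G^\rho$. We first compute $\omega_k$. To build $\fM_j$, go through the color classes in order. Each node of the current class adds a true short piece that has this node as its top and whose domain is disjoint from those already chosen, if there is one. Nodes of one class are at distance more than $\rho\ge a$, so their choices do not conflict. The resulting family is maximal, because two pieces with the same top have intersecting domains. All $k$ families together take $O(1)$ rounds.

Next we execute the Moser--Tardos algorithm on $\omega_k$, starting from the values $\omega_k(X,0)$. In one \emph{sweep} we go through the color classes in order. For each event of the current class that holds, we advance all its variables to their next entries. Listing the nodes of each class in any order, these resamplings form a run. The steps at any one node form a chain, so by (A) there are at most $M$ of them, and the table is never exhausted.

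Consider a step at $v$ in sweep $j\ge2$. At the turn of $v$ in sweep $j-1$, either $\fE_v$ was resampled, or it did not hold and one of its variables has changed since. In both cases our step points to a step in sweep $j-1$ or $j$. By induction over the steps, every step in sweep $j$ starts a chain of at least $j$ steps. By (A), sweep $M+1$ contains no step. So no event holds after $M$ sweeps, and these sweeps take $O(1)$ rounds.
\end{proof}

\section{Upper Bound for the LLL up to Shearer's Threshold}

\begin{proof}[Proof of Theorem~\ref{thm:lll}]
Apply Theorem~\ref{thm:reduction} with the constant $c$ of Theorem~\ref{thm:poly}. A probe to the new instance can be simulated by $O(1)$ probes to $G$. So Theorem~\ref{thm:poly} gives access to a solution of the new instance with $O(\log n)$ probes per query, with high probability. Lemma~\ref{lem:coloring} gives access to a coloring of $G^\rho$ with $O(\log^*n)$ probes per query. The output at a node is determined by these two labelings on a ball of constant radius. This is a \volume algorithm with $O(\log n)$ probes, and an \lca can simulate it.

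If all events have probability at most $p<p^*(d)$, choose $\eps>0$ with $(1+\eps)p<p^*(d)$. By Lemma~\ref{lem:shearer}(i), the instance has slack $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
By \cite[Theorem 1.1]{FGHMN26}, instances with $pd^{1000}<1$ can be solved in $\poly(\log\log n)$ rounds with high probability. For constant degree this also follows from \cite{FG17,RG20,GHMN26}. Apply this to the instance given by Theorem~\ref{thm:reduction} with $c=1000$. One round on $G^\rho$ costs $\rho=O(1)$ rounds on $G$, and the coloring takes $O(\log^*n)$ rounds.
\end{proof}

\appendix
\section{Missing Proof from Section~\ref{sec:prelim}}\label{sec:appendix}

We prove Theorem~\ref{thm:poly}. The algorithm is that of Beck \cite{Bec91}, with the random colors of \cite{BGR21}. The probability bound is obtained as in \cite{Bec91,GHMN26}.

\begin{proof}
Let $D=d+1$ and $q=2(ed)^{-c}$. Approximate the distribution of each variable by a dyadic one, closely enough that no event probability more than doubles. Each variable is now a function of finitely many fair bits, and each event has probability at most $q$.

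Every node picks a uniformly random color among $\lceil D^2/\sqrt q\,\rceil$ colors. It is \emph{blocked} if another node within distance $2$ picks the same color. Go through the colors in order. Each unblocked node of the current color reveals the bits of the variables it owns, one at a time. It skips every bit that belongs to a \emph{dangerous} event, meaning one whose probability given the revealed bits exceeds $\sqrt q$. No event depends on bits of two unblocked nodes of the same color, so this phase takes $O(1)$ rounds.

Revealing one bit at most doubles a conditional probability, so all conditional probabilities stay at most $2\sqrt q$. For large $c$, the LLL shows that the remaining bits can be set so that no event holds. Call a node \emph{live} if it is blocked or its event is dangerous, and let $L$ be the set of nodes within distance $1$ of a live node. An event outside $L$ has all its bits revealed and does not hold. Different components of $G[L]$ share no variables. A query in $L$ therefore explores its component and uses the lexicographically first valid completion. This costs $O(1)$ probes per node of the component, and it remains to bound the component sizes.

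Let $Z$ be a set of nodes at pairwise distance at least $5$. Its nodes are blocked independently, each with probability at most $\sqrt q$. Fix the colors and a subset $Z'\subseteq Z$. If all events of $Z'$ end up dangerous, then, given the revealed bits, they all hold with probability at least $q^{|Z'|/2}$ when the remaining bits are sampled. Unconditionally they all hold with probability at most $q^{|Z'|}$. So they all become dangerous with probability at most $q^{|Z'|/2}$. Summing over $Z'$, all nodes of $Z$ are live with probability at most $(2\sqrt q)^{|Z|}$.

In a component of $G[L]$, take a maximal set of live nodes at pairwise distance at least $5$. Every node of the component is within distance $5$ of this set, so the set is connected in $G^{11}$. If the component has at least $D^5j$ nodes, the set contains a subset of size $j$ that is connected in $G^{11}$. There are at most $n(eD^{11})^j$ candidates for this subset. So such a component exists with probability at most $n(2eD^{11}\sqrt q)^j\le n2^{-j}$, provided that $c$ is a large enough absolute constant. Taking $j=O(\log n)$, and aborting any query that finds a larger component, completes the proof.
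\end{proof}

\end{document}
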